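\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\A}{\mathbf A}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Steinness via denominators of quasi-isogenies]{Steinness of the Basic $\mathrm{GL}_n$ Local Shimura Tower via Denominators of Quasi-Isogenies}
\author{Claude}
\date{Autonomous unpublished manuscript}

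\begin{abstract}
We give a short proof of Yang's theorem that the basic local Shimura varieties for $\mathrm{GL}_n$ and $\mu=(1,1,0^{n-2})$, with $n$ odd, are Stein. The proof applies to the Rapoport--Zink tower of any $p$-divisible group over $\overline{\mathbf F}_p$ whose slopes lie strictly between $0$ and $1$, for all primes and all finite levels. Vector-valued Siegel modular forms define a map to affine space, and a computation with power series shows that this map bounds the denominator of the framing quasi-isogeny. It follows that the map is finite. The main inputs are Grothendieck--Messing theory and the semipositivity of the Hodge bundle in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hansen and Scholze have conjectured that every local Shimura variety is a Stein space \cite[Conjecture~1.10]{Han}. The classical examples are the Lubin--Tate and Drinfeld towers, and \cite[\S1.3]{Han} proposes the basic datum for $\GL_5$ and $(1,1,0,0,0)$ as a test beyond them. Yang \cite{Yan26} recently settled this case, together with its analogues for $(1,1,0^{n-2})$ in every odd rank $n$. Interest in the conjecture comes partly from Artin vanishing, through which it restricts the degrees in which representations can occur in the cohomology of the tower; see \cite[\S1.3]{Han} and \cite[\S1]{Yan26}.

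Yang builds global functions from the determinant of the Hodge bundle. Most of the work in \cite{Yan26} goes into showing that their sublevel sets are compact. This uses the perfectoid space at infinite level, stability on the Fargues--Fontaine curve, a determinant morphism, and the classification of connected components. It is also where the parity of $n$ and the shape of $\mu$ enter.

We use different functions, built from a high symmetric power of the Hodge bundle twisted by its determinant. For these functions, compactness follows from an elementary lemma on formal groups. None of the four tools just listed is needed, and the whole proof takes place at finite level.

Let $p$ be any prime, $k=\overline{\mathbf F}_p$, $W=W(k)$ and $K=W[1/p]$. Let $\mathbb H$ be a $p$-divisible group over $k$, of height $n>0$ and dimension $r$, such that
\begin{equation}\label{eq:hyp}
\mathbb H\text{ and }\mathbb H^\vee\text{ are connected.}
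\end{equation}
Equivalently, neither $0$ nor $1$ is a slope of $\mathbb H$. Denote by $(M_U)_U$ its Rapoport--Zink tower of Berkovich spaces over $K$, indexed by the compact open subgroups $U\subset\GL_n(\Qp)$, and set $U_0=\GL_n(\Zp)$. This is the local Shimura tower for $\GL_n$, the cocharacter $\mu=(1^{n-r},0^r)$, and the class $b$ of the isocrystal of $\mathbb H$ \cite[Theorem~24.2.5]{SW20}. Condition \eqref{eq:hyp} holds whenever $b$ is basic and $0<r<n$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp}. For each compact open $U\subset\GL_n(\Qp)$ there is an admissible affinoid covering
\[
M_U=\bigcup_{m\ge0}X_m,\qquad X_m\subset\Int_{M_U}(X_{m+1}),
\]
in which each $X_m$ is a Weierstrass domain of $X_{m+1}$. Thus $\mathcal O(X_{m+1})$ has dense image in $\mathcal O(X_m)$, and $M_U$ is Stein. Every locus of fixed height in $M_U$ has such a covering as well.
\end{theorem}

\begin{theorem}\label{thm:finite}
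Assume \eqref{eq:hyp}. For some $d$ there is a finite morphism $\Psi:M_{U_0}\to(\A^d_K)^{\an}$.
\end{theorem}

Here $\Int$ denotes the topological interior. Taking $\mathbb H$ isoclinic, $n\ge3$ odd and $r=n-2$ gives Theorems~1.1 and~1.2 of \cite{Yan26}, the latter by restricting $\Psi$ to one height.

\smallskip\noindent\textit{Outline of the proof.}
Let $(\mathcal H,\rho)$ be the universal framed group, and let $\omega$ be the Hodge bundle of $\mathcal H\times\mathcal H^\vee$, which has rank $n$. Over $X=M_{U_0}$, the crystalline framing $\alpha$ embeds $\omega$ in a trivial bundle. It therefore turns Siegel modular forms with values in
\[
\Sym^{(n+1)w}\omega\otimes(\det\omega)^{w}
\]
into tuples of analytic functions on $X$. For suitable $w$, finitely many such forms generate this bundle in characteristic zero, and they define $\Psi$.

For $x\in X$, let $e(x)$ be the least $e$ such that $p^e\rho_x$ and $p^e\rho_x^{-1}$ are homomorphisms modulo $p^2$. A homomorphism of formal groups whose differential vanishes modulo a high power of $p$ has no terms of low degree modulo $p^2$, and so is divisible by $p$ there. By minimality of $e(x)$, the map $\alpha_x|_\omega$ must then have norm at least $p^{e(x)-c}$ for a constant $c$. Its $n$-th exterior power has norm at least $p^{-ne(x)}$ for trivial reasons. The exponent $n+1$ makes the first bound outweigh the second:
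\[
|\Psi(x)|\ge p^{w(e(x)-(n+1)c)}.
\]
Points with bounded $e(x)$ reduce modulo $p$ into a fixed projective scheme, so $\Psi$ is proper. Its fibres are discrete because it determines the period map. Hence it is finite.

Several ideas are taken from \cite{Yan26}: realizing $\mathcal H\times\mathcal H^\vee$ by abelian schemes, converting modular forms into functions through $\alpha$, and deducing finiteness from compact sublevels and the period map. Lemma~\ref{lem:fibres} and Section~\ref{subsec:finite} follow the corresponding arguments there, although no result of \cite{Yan26} is assumed. The scheme of subgroups in Lemma~\ref{lem:compact} and the morphism in Lemma~\ref{lem:siegel} are constructions of Rapoport and Zink \cite[2.22 and Chapter~6]{RZ96}. What is new is the choice of weight and the estimate of Section~\ref{sec:uniform}. The argument is a $p$-adic analogue of Siegel's theorem that a bounded domain with a compact quotient is a domain of holomorphy \cite{Sie50}.

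\smallskip\noindent\textit{Organization.}
We define $\Psi$ in Section~\ref{sec:hodge}, bound it from below in Section~\ref{sec:uniform}, and deduce both theorems in Section~\ref{sec:stein}. Appendix~\ref{app:siegel} supplies the map to the Siegel moduli space and the modular forms.

\section{Hodge bundles and vector-valued functions}\label{sec:hodge}

\subsection{The framing group and its double}\label{subsec:framing}
Let $\mathfrak M$ be the Rapoport--Zink space of $\mathbb H$. Its points over a $W$-scheme $S$ on which $p$ is nilpotent are the $p$-divisible groups $\mathcal H/S$ with a quasi-isogeny $\rho:\mathbb H_{\bar S}\dashrightarrow\mathcal H_{\bar S}$, where $\bar S=S\otimes_Wk$. It is a formal scheme, locally formally of finite type over $W$ \cite[Theorem~2.16]{RZ96}. Its generic fibre $X=M_{U_0}$ is separated and has no boundary \cite[Lemmes~2.5.10 and~2.5.11]{Far01}. We do not fix the height of $\rho$.

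For a $p$-divisible group $G$, let $D(G)$ be the dual of the Lie algebra of its universal vector extension. It contains the module $\omega_G$ of invariant differentials as a local direct summand. We use Grothendieck--Messing theory in the following form \cite[Chapter~IV and Theorem~V.1.6]{Mes72}.

\begin{itemize}
\item[(GM)] Let $R$ be the valuation ring of a complete extension of $K$, and let $G_1,G_2$ be $p$-divisible groups over $R$. A homomorphism $\phi:G_1\to G_2$ over $R/p^2$ induces an $R$-linear map $D(\phi):D(G_2)\to D(G_1)$, additively and functorially. For $c\ge2$, the homomorphism $\phi$ lifts to $R/p^c$ if and only if $D(\phi)$ carries $\omega_{G_2}$ into $\omega_{G_1}$ modulo $p^c$. The lift then acts on invariant differentials by $D(\phi)\bmod p^c$.
\end{itemize}
This holds also for $p=2$, since the divided powers on $p^2R/p^cR$ are nilpotent for every prime.

Fix a lift $\mathbb H_0$ of $\mathbb H$ to $W$. With $(\mathcal H,\rho)$ the universal object, put
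\[
\mathbb G=\mathbb H_0\times\mathbb H_0^\vee,\qquad
\mathcal G=\mathcal H\times\mathcal H^\vee,\qquad
\varrho=\rho\times(\rho^\vee)^{-1},\qquad
\omega=\omega_{\mathcal G},\qquad N=D(\mathbb G)[1/p].
\]
By \eqref{eq:hyp}, both $\mathbb G$ and $\mathcal G$ are formal Lie groups, of dimension $n$. The quasi-isogeny $\varrho$ induces the crystalline framing
\[
\alpha:D(\mathcal G)|_X\xrightarrow{\ \sim\ }N\otimes_K\mathcal O_X,
\]
which is compatible with base change \cite[Proposition~5.15]{RZ96}. The subbundle $\alpha(\omega)=\alpha(\omega_{\mathcal H})\oplus\alpha(\omega_{\mathcal H^\vee})$ defines a morphism
\[
\pi:X\longrightarrow\Gr(n,N)^{\an}.
\]
It factors through a closed subvariety which is a product of two Grassmannians, and its first component is the crystalline period map. That map is \'etale (\cite[Proposition~5.17]{RZ96}, \cite[Lemme~2.5.11]{Far01}), so $\pi$ has discrete fibres.

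For $x\in X$, let $R_x$ be the valuation ring of the completed residue field of $x$. A subscript $x$ on a group or bundle over $\mathfrak M$ denotes its pullback along $\Spf R_x\to\mathfrak M$. For example, $\omega_x$ is a free $R_x$-module. Quasi-isogenies lift uniquely along nilpotent thickenings, so we regard $\rho_x$ and $\varrho_x$ as quasi-isogenies over $R_x/p^2$, with sources $\mathbb H_0$ and $\mathbb G$. By the construction of $\alpha$, its fibre at $x$ is
\begin{equation}\label{eq:alpha}
\alpha_x=p^{-e}D(p^e\varrho_x)
\end{equation}
for any $e$ such that $p^e\varrho_x$ is a homomorphism over $R_x/p^2$.

We take $|p|=p^{-1}$. If $\Lambda$ is a finite free $R_x$-module, the norm of a vector in $\Lambda[1/p]$ is the largest absolute value of its coordinates in a basis of $\Lambda$. For $N$ and the spaces built from it we use the lattice $D(\mathbb G)$. We have $\|u\otimes v\|=\|u\|\,\|v\|$, and Gauss's lemma gives $\|v^j\|=\|v\|^j$ in $\Sym^j$.

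\subsection{Generators and the function map}

\begin{proposition}\label{prop:generators}
There is an integer $w\ge1$ for which the bundle
\[
\mathcal V=\Sym^{(n+1)w}\omega\otimes(\det\omega)^w
\]
has sections $\sigma_1,\dots,\sigma_q$ over $X$ satisfying $\mathcal V_x\subset\sum_iR_x\,\sigma_i(x)$ for all $x\in X$.
\end{proposition}

\begin{proof}
Let $\mathcal A\to\mathscr S$ be the universal abelian scheme over the Siegel moduli scheme of Appendix~\ref{app:siegel}. By Lemma~\ref{lem:generation}, there is $w\ge1$ such that $\mathcal V_{\mathcal A}=\Sym^{(n+1)w}\omega_{\mathcal A}\otimes(\det\omega_{\mathcal A})^w$ is generated over $\mathscr S_K$ by finitely many sections $\tau_i$. After multiplying them by a power of $p$, we may assume that they extend to $\mathscr S$. The coherent sheaf $\mathcal V_{\mathcal A}/\sum_i\mathcal O_{\mathscr S}\tau_i$ vanishes on $\mathscr S_K$. Since $\mathscr S$ is noetherian, this sheaf is killed by some power $p^t$.

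Lemma~\ref{lem:siegel} gives a morphism $\kappa:\mathfrak M\to\widehat{\mathscr S}$ with $\kappa^*\mathcal V_{\mathcal A}\simeq\mathcal V$. Pullback is right exact, so the sections $\sigma_i=p^{-t}\kappa^*\tau_i$ have the required property.
\end{proof}

The framing induces a map
\[
\alpha_*:\mathcal V|_X\longrightarrow P\otimes_K\mathcal O_X,\qquad
P=\Sym^{(n+1)w}N\otimes\bigl(\textstyle\bigwedge^nN\bigr)^{\otimes w}.
\]
A basis of $D(\mathbb G)$ gives a basis of $P$. Taking coordinates in it, we obtain
\[
\Psi=(\alpha_*\sigma_1,\dots,\alpha_*\sigma_q):X\longrightarrow(\A_K^d)^{\an},\qquad d=q\dim P.
\]
Write $|\Psi(x)|=\max_i\|\alpha_*\sigma_i(x)\|$ for the largest absolute value of a coordinate. By Proposition~\ref{prop:generators},
\begin{equation}\label{eq:dominate}
|\Psi(x)|\ge\|\alpha_*s\|\qquad\text{for all }s\in\mathcal V_x.
\end{equation}

\begin{lemma}\label{lem:fibres}
Every fibre of $\Psi$ is discrete.
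\end{lemma}

\begin{proof}
Near a point $x$, choose a generator $\delta$ of $\det\omega$ and write $\sigma_i=u_i\otimes\delta^w$. Let $\ell_a$ run through the coordinates of $(\bigwedge^n\alpha)(\delta)$; these are the Pl\"ucker coordinates of $\pi$. Let $f_j$ run through the coordinates of all the vectors $(\Sym^{(n+1)w}\alpha)(u_i)$. The coordinates of $\Psi$ are then the products $f_j\ell_{a_1}\cdots\ell_{a_w}$.

Since $\alpha_x$ is injective and some $\sigma_i(x)$ is nonzero, some $f_j\ell_a$ is invertible near $x$. There, each
\[
\ell_b/\ell_a=(f_j\ell_a^{w-1}\ell_b)/(f_j\ell_a^w)
\]
is a quotient of two coordinates of $\Psi$. So in a neighbourhood of $x$, the fibre of $\Psi$ through $x$ lies in the fibre of $\pi$ through $x$, which is discrete.
\end{proof}

\section{Uniform bounds for denominators}\label{sec:uniform}

For $x\in X$ and $e\in\mathbf Z$, the quasi-isogeny $p^e\varrho_x$ is a homomorphism over $R_x/p^2$ if and only if both $p^e\rho_x$ and $p^e\rho_x^{-1}$ are. In that case $p^e\varrho_x^{-1}$ is a homomorphism too, and $e\ge0$ because the composite is $p^{2e}$. Let $e(x)$ be the least such $e$.

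The next lemma refines the familiar fact that, in characteristic $p$, a homomorphism of formal groups with zero differential factors through Frobenius.

\begin{lemma}\label{lem:divisible}
There is an integer $c\ge2$, depending only on $\mathbb G$, with the following property. Let $x\in X$ and $R=R_x$, and let $\phi:\mathbb G\to\mathcal G_x$ be a homomorphism over $R/p^2$. If
\[
D(\phi)(\omega_x)\subset p^cD(\mathbb G)\otimes_WR,
\]
then $\phi$ is $p$ times a homomorphism over $R/p^2$.
\end{lemma}

\begin{proof}
Write $\mathbb G=\Spf W[[T_1,\dots,T_n]]$, with origin $T=0$. The coordinate ring of $\mathbb G[p]\otimes W/p^2$ is an Artin local ring. Choose $c\ge2$ so that all monomials in the $T_\nu$ of degree $p^{c-1}$ vanish in it.

By (GM), $\phi$ lifts to a homomorphism $\phi'$ over $R/p^c$ which kills all invariant differentials of $\mathcal G_x$. These generate the module of all differentials. Hence, in formal coordinates on $\mathcal G_x$, each component $\sum_{I\ne0}a_IT^I$ of $\phi'$ has zero derivative. That is,
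\[
i_\nu a_I=0\quad\text{in }R/p^c\qquad\text{for all }I=(i_1,\dots,i_n)\text{ and all }\nu.
\]
If $0<|I|<p^{c-1}$, then some $i_\nu$ has $p$-adic valuation at most $c-2$, and so $a_I\equiv0\pmod{p^2}$. Thus $\phi$ has no terms of degree less than $p^{c-1}$. By the choice of $c$, it vanishes on $\mathbb G[p]$ over $R/p^2$. It therefore factors through multiplication by $p$.
\end{proof}

\begin{theorem}\label{thm:bound}
For every $x\in X$,
\[
|\Psi(x)|\ge p^{w(e(x)-(n+1)c)}.
\]
\end{theorem}

\begin{proof}
Put $e=e(x)$. By minimality, the homomorphism $p^e\varrho_x$ is not divisible by $p$. Lemma~\ref{lem:divisible} and \eqref{eq:alpha} give a vector $v\in\omega_x$ with $\|p^e\alpha_xv\|>p^{-c}$, that is,
\begin{equation}\label{eq:vector}
\|\alpha_xv\|>p^{e-c}.
\end{equation}

Let $\delta$ generate $\det\omega_x$. Since $\omega_x$ is a direct summand of $D(\mathcal G_x)$, the vector $\delta$ has norm $1$ in $\bigwedge^nD(\mathcal G_x)$. The map $p^e\alpha_x^{-1}=D(p^e\varrho_x^{-1})$ is integral, so $\bigwedge^n\alpha_x^{-1}$ has operator norm at most $p^{ne}$. Hence
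\begin{equation}\label{eq:det}
\|(\textstyle\bigwedge^n\alpha_x)(\delta)\|\ge p^{-ne}.
\end{equation}

Now apply \eqref{eq:dominate} to $s=v^{(n+1)w}\otimes\delta^w\in\mathcal V_x$. By \eqref{eq:vector} and \eqref{eq:det},
\[
|\Psi(x)|\ge p^{(n+1)w(e-c)}\,p^{-nwe}=p^{w(e-(n+1)c)}.\qedhere
\]
\end{proof}

\section{Compact sublevels and Stein exhaustion}\label{sec:stein}

\subsection{Points with bounded denominator}

\begin{lemma}\label{lem:compact}
For each integer $m\ge0$, the set $\{x\in X:e(x)\le m\}$ lies in a compact subset of $X$.
\end{lemma}

\begin{proof}
The finite locally free closed subgroup schemes of $\mathbb H[p^{2m}]$ are parametrized by a projective $k$-scheme $Z$. Indeed, they form a closed subscheme of the finite union of Grassmannians that parametrizes locally free quotients of the vector space $\mathcal O(\mathbb H[p^{2m}])$. Divide $\mathbb H_Z$ by the universal subgroup, and frame the quotient by $p^{-m}$ times the projection. This defines a morphism $Z\to\mathfrak M$.

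Cover $Z$ by finitely many affine opens $Z_j$, each mapping into an affine open $\Spf B_j$ of $\mathfrak M$. Since $Z_j$ is a scheme, the map $B_j\to\mathcal O(Z_j)$ kills an ideal of definition $I_j$. The set
\[
Y_j=\{y\in(\Spf B_j)_\eta:\ |f(y)|\le|p|\text{ for all }f\in I_j\}
\]
is the first affinoid in the standard exhaustion of the generic fibre $(\Spf B_j)_\eta$ \cite[5.5]{RZ96}. In particular it is compact.

Suppose $e(x)\le m$. Over $R_x/p$, the maps $p^m\rho_x$ and $p^m\rho_x^{-1}$ are isogenies with composite $p^{2m}$. So $\ker(p^m\rho_x)$ is a point of $Z(R_x/p)$, and its image in $\mathfrak M(R_x/p)$ is the reduction of $x$. As $\Spec R_x/p$ has only one point, it maps into some $Z_j$. Then $x$ is given by a homomorphism $B_j\to R_x$ sending $I_j$ into $pR_x$, so $x\in Y_j$.
\end{proof}

\subsection{Finiteness and the exhaustion}\label{subsec:finite}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
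The inverse image under $\Psi$ of a compact set is closed, and $|\Psi|$ is bounded on it. By Theorem~\ref{thm:bound}, so is $e(x)$. By Lemma~\ref{lem:compact}, the inverse image is compact.

The morphism $\Psi$ is the composite of its graph, which is a closed immersion, and a base change of the structure morphism of $X$. Since $X$ is separated and has no boundary, the same holds for $\Psi$. Thus $\Psi$ is proper in Berkovich's sense. Its fibres are compact and, by Lemma~\ref{lem:fibres}, discrete. A proper morphism with finite fibres is finite \cite[Corollary~3.3.8]{Ber90}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The compact group $U$ preserves a lattice, so it is conjugate to an open subgroup $U'\subset U_0$. The Hecke action gives $M_U\simeq M_{U'}$, and $M_{U'}\to M_{U_0}$ is finite \'etale. Let $Y$ be $M_U$ or any open and closed subspace of it, for instance a locus of fixed height. Composing with $\Psi$ gives a finite morphism
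\[
(F_1,\dots,F_d):Y\longrightarrow(\A^d_K)^{\an}.
\]

Let $X_m$ be the inverse image of the closed polydisc of radius $p^m$. By finiteness, $X_m$ is affinoid. The $X_m$ cover $Y$ admissibly, because the polydiscs cover affine space admissibly. The open set $\{\max_i|F_i|<p^{m+1}\}$ lies between $X_m$ and $X_{m+1}$, so $X_m\subset\Int(X_{m+1})$. Finally, $X_m$ is the Weierstrass domain of $X_{m+1}$ defined by $|p^mF_i|\le1$ for $1\le i\le d$. Hence
\[
\mathcal O(X_m)=\mathcal O(X_{m+1})\langle t_1,\dots,t_d\rangle/(t_i-p^mF_i)_i.
\]
The polynomials in the $t_i$ are dense in this algebra, and they lie in the image of $\mathcal O(X_{m+1})$.
\end{proof}

\appendix

\section{A Siegel realization of the formal moduli space}\label{app:siegel}

Fix an integer $N_0\ge3$ prime to $p$ and a primitive $N_0$-th root of unity in $W$. Let $\mathscr S/W$ be the moduli scheme of principally polarized abelian schemes of dimension $n$ with symplectic level-$N_0$ structure. It is smooth and quasi-projective. Write $\mathcal A$ for the universal abelian scheme, $\omega_{\mathcal A}$ for its rank-$n$ bundle of invariant differentials, and $\widehat{\mathscr S}$ for the $p$-adic completion of $\mathscr S$. Both lemmas below are standard; we include proofs for completeness.

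\subsection{The formal morphism}

\begin{lemma}\label{lem:siegel}
There is a morphism $\kappa:\mathfrak M\to\widehat{\mathscr S}$ with $\kappa^*\mathcal A[p^\infty]\simeq\mathcal G$. In particular $\kappa^*\omega_{\mathcal A}\simeq\omega$.
\end{lemma}

\begin{proof}
Every group of the form $H\times H^\vee$ has the antisymmetric self-duality $\lambda_{\mathrm{hyp}}(u,v)=(v,-u)$, and $\varrho$ respects these self-dualities.

\emph{The base point.} The Newton polygon of $\mathbb G_k$ is symmetric. By the solution of Manin's problem \cite[\S1]{Tat71}, it is the Newton polygon of an abelian variety $A_0/k$. After an isogeny, $A_0$ has a principal polarization $\lambda_0$ \cite[\S23]{Mum70}. Fix a level structure on $A_0$.

There is a quasi-isogeny $\zeta:A_0[p^\infty]\dashrightarrow\mathbb G_k$ with $\zeta^*\lambda_{\mathrm{hyp}}=\lambda_0$, because any two antisymmetric quasi-isogenies $\mathbb G_k\dashrightarrow\mathbb G_k^\vee$ are equivalent under a self-quasi-isogeny of $\mathbb G_k$. To check this, decompose by slopes. For $s\ne1/2$, such a form on the parts of slopes $s$ and $1-s$ is just an identification of one part with the dual of the other. Two identifications differ by a self-quasi-isogeny of one part. On the part of slope $1/2$, the form is a nondegenerate Hermitian form over the quaternion division algebra over $\Qp$. It can be diagonalized, and it then has an orthonormal basis because the reduced norm maps onto $\Qp^\times$.

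\emph{The construction modulo $p$.} For abelian schemes $A,A'$ over an affine base, a homomorphism $A\to A'$ is divisible by $p^m$ exactly when it kills $A[p^m]$. Consequently:
\begin{itemize}
\item[$(*)$] an element of $\Hom(A,A')[1/p]$ is a homomorphism if it induces a homomorphism of $p$-divisible groups.
\end{itemize}
Let $S$ be affine and $(\mathcal H,\rho)\in\mathfrak M(S)$. Choose $m$ such that $p^m\varrho\zeta$ is an isogeny over $\bar S$. Let $\bar A$ be the quotient of $A_{0,\bar S}$ by its kernel, and let $f$ be $p^{-m}$ times the projection. Then $f$ is an invertible element of $\Hom(A_{0,\bar S},\bar A)[1/p]$, and we have an isomorphism
\[
\epsilon:\bar A[p^\infty]\xrightarrow{\ \sim\ }\mathcal G_{\bar S},\qquad \epsilon\circ f[p^\infty]=\varrho\zeta.
\]
By $(*)$, these properties determine $(\bar A,f,\epsilon)$ up to unique isomorphism.

The quasi-isogeny $\bar\lambda=(f^\vee)^{-1}\lambda_0f^{-1}$ induces $\lambda_{\mathrm{hyp}}$ on $\mathcal G_{\bar S}$, so it is an isomorphism by $(*)$. It is a polarization, since for large $j$ its multiple $p^{2j}\bar\lambda$ is the pullback of $\lambda_0$ along the isogeny $p^jf^{-1}$. As $p\nmid N_0$, the map $f$ carries the level structure of $A_0$ to one on $\bar A$.

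\emph{Lifting.} By the Serre--Tate theorem \cite[Theorem~1.2.1]{Kat81}, lifting abelian schemes and their homomorphisms from $\bar S$ to $S$ is equivalent to lifting their $p$-divisible groups and the induced homomorphisms. So $(\mathcal G,\lambda_{\mathrm{hyp}})$ determines a lift $(A,\lambda)$ of $(\bar A,\bar\lambda)$ with $A[p^\infty]\simeq\mathcal G$. The map $\lambda$ is a principal polarization, as this is a condition on geometric fibres. The level structure lifts uniquely because $A[N_0]$ is \'etale. By uniqueness, each step is functorial in $S$, and we obtain $\kappa$.
\end{proof}

\subsection{Hodge generators in characteristic zero}
We use two classical facts.
\begin{enumerate}
\item[(a)] The line bundle $\det\omega_{\mathcal A}$ is ample on the Siegel moduli scheme \cite[Theorem~V.2.5]{FC90}.
\item[(b)] Let $S$ be the complement of a simple normal crossings divisor in a smooth projective complex variety $S'$. If $A/S$ is a polarized abelian scheme with unipotent local monodromy, then $\omega_A$ extends to a nef vector bundle on $S'$.
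\end{enumerate}
Statement (b) is the weight-one case of the semipositivity theorem of Griffiths, Fujita, Kawamata and Zucker; see \cite[\S4]{Kaw81} or \cite[Theorem~5.21]{FF14}.

\begin{lemma}\label{lem:generation}
For each $a\ge1$ there is $w\ge1$ such that $\Sym^{aw}\omega_{\mathcal A}\otimes(\det\omega_{\mathcal A})^w$ is generated on $\mathscr S_K$ by finitely many global sections.
\end{lemma}

\begin{proof}
The variety and the bundle are defined over a number field, and global generation is unaffected by extension of the ground field. So we may work with the complex Siegel variety $S$. Choose a smooth projective compactification $S'$ with simple normal crossings boundary. The local monodromies of $\mathcal A$ are quasi-unipotent and congruent to $1$ modulo $N_0\ge3$, hence unipotent. By (b), $\omega_{\mathcal A}$ has a nef extension $E$ to $S'$.

Let $L$ be an ample line bundle on $S'$. By (a), there is $t\ge1$ such that $(\det\omega_{\mathcal A})^t\otimes L^{-1}$ is globally generated on $S$. The bundle $\Sym^{at}E$ is nef, so $\Sym^{at}E\otimes L$ is ample, and its $j$-th symmetric power is globally generated for large $j$ \cite[Theorems~6.2.12 and~6.1.10]{Laz04}. The same then holds for the quotient $\Sym^{atj}E\otimes L^j$. Restrict this bundle to $S$ and tensor it with $((\det\omega_{\mathcal A})^t\otimes L^{-1})^j$. This gives global generation for $w=tj$. Finitely many sections suffice because $S$ is quasi-compact.
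\end{proof}

\end{document}
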